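\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\ttwo}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{A mean square estimate on $GL(5)$ and\\ subconvexity for $GL(5)\times GL(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a mean square estimate for the Fourier coefficients of a cusp form on $GL(5)$ along the stabilizer of a plane. It amounts to square root cancellation in sums of $GL(5)$ Hecke eigenvalues against Kloosterman sums, in a range where Voronoi summation lengthens the sum. Let $\pi$ be a self-dual cusp form of full level on $GL(5)$, tempered at infinity. We deduce that $L(\frac12,\pi\times\sigma)\ll p^{7/6+\ep}$ for $PGL(2)$ newforms $\sigma$ of prime level $p$, and that $L(\frac12+it,\pi)\ll (1+|t|)^{7/6+\ep}$. In both cases the convexity exponent is $5/4$.
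\end{abstract}

\section{Introduction}\label{sec:intro}

The analytic continuation and functional equation of an automorphic $L$-function lead to the convexity bound for its values on the critical line. Improving that bound by a power of the conductor is the subconvexity problem. Most results come from one of two sources. The first is the estimation of a moment, often a first moment with nonnegative terms, as in the work of Conrey and Iwaniec \cite{CI} and in Li's theorem on self-dual forms on $GL(3)$ \cite{Li}. The second is the direct study of an integral representation, as in Bernstein--Reznikov \cite{BR} and Michel--Venkatesh \cite{MV}. Nelson \cite{Nelson} combined the two, and obtained subconvexity in the $t$-aspect for standard $L$-functions of every degree, with a very small saving in the exponent.

Consider the first moment of $L(\half,\pi\times\sigma)$, with $\pi$ fixed on $GL(n)$ and $\sigma$ varying on $PGL(2)$. The Kuznetsov formula turns it into sums of the coefficients of $\pi$ against Kloosterman sums, of length $c^2$ for the modulus $c$. Voronoi summation \cite{MSvor} changes that length to $c^{n-2}$. This is a gain for $n=3$. For $n=4$ the length is unchanged, which is the origin of the reciprocity laws of Blomer--Li--Miller \cite{BLM} and Blomer--Khan \cite{BK}. For $n=5$ it is a loss. The bounds for the fifth moment of $L(\half,\sigma)$ in \cite{KY,BK} concern the case where $\pi$ is an Eisenstein series, and use the factorization of its $L$-function.

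In this paper we treat cusp forms on $GL(5)$. Our starting point is the setting of Miller and Schmid \cite{MS}, who average automorphic distributions against a character of a unipotent group and then integrate over its stabilizer. They assume an open orbit on a flag variety, as happens for Eulerian integrals such as that of the exterior square $L$-function. We use the unipotent group of the exterior square integral on $GL(5)$ \cite{JSext}, but integrate only over a one-dimensional torus. There is then no open orbit, and the integral is the first moment just described. What makes it accessible is an open orbit of another kind: the stabilizer of a plane in $PGL(5)$ has an open coadjoint orbit, as do all maximal parabolics with coprime block sizes \cite{El}. Hecke's argument, which bounds Fourier coefficients in mean square by the supremum of the form, therefore loses nothing on this subgroup. The outcome is theorem~\ref{mainthm}. We know of no earlier subconvex bound in the level of $\sigma$ for a cuspidal $\pi$ on $GL(5)$.

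\section{Statement of the main theorem}\label{sec:statement}

Let $\A$ denote the adeles of $\Q$. Throughout, $\pi$ is a cuspidal automorphic representation of $GL(5,\A)$ with trivial central character, such that
\begin{equation}\label{hyp}
\text{$\pi_\ell$ is unramified for every prime $\ell$, and $\pi_\infty$ is tempered.}
\end{equation}
Implied constants may depend on $\pi$ and on $\ep>0$. The symmetric fourth power of a holomorphic or Maass cuspidal eigenform for $SL(2,\Z)$ is a self-dual example \cite{Kim}.

Let $\alpha_\ell=(\alpha_{\ell,1},\dots,\alpha_{\ell,5})$ be the Satake parameter at $\ell$. Define a multiplicative function $A(n,m)$ by the Schur polynomials $A(\ell^a,\ell^b)=s_{(a+b,b)}(\alpha_\ell)$. The contragredient $\widetilde\pi$ has coefficients $\overline{A(n,m)}$. If $\sigma$ is a generic automorphic representation of $PGL(2,\A)$ of level one, with Hecke eigenvalues $\lambda_\sigma(n)$, then
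\begin{equation}\label{dirichlet}
L(s,\pi)=\sum_{n\ge1}\frac{A(n,1)}{n^s}\,,\qquad
L(s,\pi\times\sigma)=\sum_{n,m\ge1}\frac{A(n,m)\lambda_\sigma(n)}{(nm^2)^s}\,.
\end{equation}
Our $L$-functions include all finite Euler factors and no archimedean one. We do not assume the Ramanujan conjecture at finite places. We use only the following consequences of Rankin--Selberg theory and unitarity \cite{JS}:
\begin{equation}\label{bounds}
\sum_{nm^2\le X}|A(n,m)|^2\ll X,\qquad |\alpha_{\ell,i}|\le\ell^{1/2},\qquad \prod_{i=1}^5\max(1,|\alpha_{\ell,i}|)\le\ell .
\end{equation}
The last holds because the multiset of the $|\alpha_{\ell,i}|$ is stable under inversion, so at most two of them exceed $1$.

A self-dual $\pi$ is of orthogonal type, and a cuspidal $\sigma$ on $PGL(2)$ is of symplectic type. Lapid \cite{Lapid} proved that the completed $L$-function of such a pair is nonnegative at $\half$. By (\ref{hyp}) its archimedean factor is positive there. Hence
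\begin{equation}\label{positive}
L(\half,\pi\times\sigma)\ \ge\ 0\qquad\text{if $\pi$ is self-dual.}
\end{equation}

\begin{thm}\label{mainthm}
Suppose that $\pi$ satisfies {\rm(\ref{hyp})} and is self-dual.

{\rm a)} Fix $B>0$. For a prime $p$, let $\mathcal F(p)$ be the set of newforms for $\Gamma_0(p)$ which are either holomorphic of weight at most $B$, or Maass forms of eigenvalue at most $B$. Then
\[
\sum_{\sigma\in\mathcal F(p)}L(\half,\pi\times\sigma)\ \ll_B\ p^{7/6+\ep}.
\]
In particular $L(\half,\pi\times\sigma)\ll_B p^{5/4-1/12+\ep}$ for every $\sigma\in\mathcal F(p)$.

{\rm b)} Let $u_j$ run through the Hecke--Maass cusp forms for $SL(2,\Z)$, with eigenvalues $\frac14+t_j^2$, $t_j>0$. For $T\ge1$,
\[
\sum_{t_j\le T}L(\half,\pi\times u_j)\ +\ \int_0^T|L(\half+it,\pi)|^2\,dt\ \ll\ T^{7/3+\ep}.
\]
In particular
\[
L(\half,\pi\times u_j)\ll t_j^{5/2-1/6+\ep},\qquad L(\half+it,\pi)\ll(1+|t|)^{5/4-1/12+\ep}.
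\]
\end{thm}

The convexity exponents in these three bounds are $5/4$, $5/2$ and $5/4$. The theorem falls short of the Lindel\"of hypothesis on average, which would give $p^{1+\ep}$ and $T^{2+\ep}$. We do not treat composite levels.

The new ingredient is a mean square estimate, proposition~\ref{key} below. It does not require self-duality. Write $e(x)=e^{2\pi ix}$, and $S(a,b;c)$ for the Kloosterman sum. The simplest classical form of the estimate is as follows.

\begin{thm}\label{meansquare}
Suppose that $\pi$ satisfies {\rm(\ref{hyp})}, and let $w\in C_c^\infty(0,\infty)$. For $C\ge1$,
\[
\sum_{t\le C}\ \Big|\sum_{mc=t}m\sum_{n\ge1}A(n,m)\,S(n,1;c)\,w(n/c^2)\Big|^2\ \ll_w\ C^4 .
\]
\end{thm}

The part with $m=1$ has about $t^2$ terms of size $t^{1/2}$, so the theorem asserts square root cancellation on average over $t$. For that part, Weil's bound gives $C^{6+\ep}$ and the large sieve gives $C^{5}$.

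Here is an informal account of the exponent $7/6$. The central value at level $p$ is the sum of two Dirichlet polynomials, of lengths $X_1$ and $X_2$ with $X_1X_2=p^5$. The second carries the root number of $\sigma$. After summation over $\sigma$, the first involves moduli up to $X_1^{1/2}$ which are divisible by $p$, and the mean square estimate bounds it by $p+p^{1/2}X_1^{1/4}$. The second involves moduli only up to $(X_2/p)^{1/2}$. These are small enough for the functional equations of the character twists of $\pi$ to help, and the bound is $X_2^{1/2}$. The choice $X_1=p^{8/3}$ balances the two.

\section{Unfolding along the stabilizer of a plane}\label{sec:unfolding}

Let $\psi$ be the character of $\A/\Q$ whose real component is $e(x)$. For a unipotent group $U$ we give $[U]=U(\Q)\backslash U(\A)$ measure one. We write $n_{ij}(x)=1+xE_{ij}$, and $\langle ij,kl,\dots\rangle$ for the subgroup of $G=GL(5)$ generated by the corresponding root groups. Put $a(z)=\diag(z,z,1,1,1)$.

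Let $\phi$ be a smooth vector in $\pi$. It is a bounded function on $G(\A)$. For the group $D=\langle12,14,15,25,34,35,45\rangle$, define
\[
\phi^D(g)=\int_{[D]}\phi(dg)\,\psi(-d_{12}-d_{34}-d_{45})\,dd .
\]
Both $n_{24}$ and $n_{32}$ normalize $D$ and fix this character. Thus we can form
\begin{equation}\label{JK}
K(g)=\int_{\A/\Q}\phi^D(n_{24}(u)g)\,du,\qquad J(g)=\int_{\A/\Q}\phi^D(n_{32}(y)g)\,dy .
\end{equation}
The coefficient $K$ is the one which contains the first moment. It is left invariant under $n_{13}(\Q)$.

\begin{prop}\label{key}
Uniformly for $z\in\A^\times$,
\[
\int_{\A/\Q}\big|K(n_{13}(x)a(z))\big|^2\,dx\ \ll_\phi\ |z|^4 .
\]
\end{prop}

\begin{proof}
We begin by estimating $J$. The stabilizer of the plane spanned by $e_1,e_3$ has the abelian unipotent radical $U=\langle12,14,15,32,34,35\rangle$. Its Levi component $M=GL(2)\times GL(3)$ acts on the coordinates $(1,3)$ and $(2,4,5)$. Let $\phi_0$ be the Fourier coefficient of $\phi$ along $U$ for the character $\psi(u_{12}+u_{34})$. The stabilizer of this character in $M$ is
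\[
S=\Big\{\Big(h,\ttwo hv0\lambda\Big)\ \Big|\ h\in GL(2),\ \lambda\in GL(1)\Big\},
\]
with unipotent radical $V=\langle25,45\rangle$. Since $UV$ is generated by $D$ and $n_{32}$, the function $J$ is the Fourier coefficient of $\phi_0$ along $V$ for the character $\psi(v_{45})$. The stabilizer of that character in $S$ is $S_1V$. Here $S_1$ is generated by the elements $\nu(x)=n_{13}(x)n_{24}(x)$ and by the torus $T_1$, the product of the center of $G$ with $a(GL(1))$. These are the Fourier expansions of \cite{JSext}.

Bessel's inequality on $[U]$ and on $[V]$ gives, for every $g\in G(\A)$,
\begin{equation}\label{bessel}
\begin{gathered}
\sum_{\gamma\in S(\Q)\backslash M(\Q)}|\phi_0(\gamma g)|^2\ \le\ \|\phi\|_\infty^2\,,\\
\sum_{\gamma\in (S_1V)(\Q)\backslash S(\Q)}|J(\gamma g)|^2\ \le\ \int_{[V]}|\phi_0(vg)|^2\,dv\,.
\end{gathered}
\end{equation}
Let $M_z$ be the set of elements of $M(\A)$ for which both determinants have absolute value in $[\,|z|/2,\,2|z|\,]$. Then $M_z=a(z)M_1$, and the volume of $M(\Q)\backslash M_z$ is finite and independent of $z$. We integrate the first inequality over this quotient, unfold, insert the second, and unfold again. Let $N_M=\langle13,24,25,45\rangle$, a maximal unipotent subgroup of $M$. The result is
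\begin{equation}\label{unfolded}
\begin{gathered}
\int_{T_1(\Q)N_M(\A)\backslash M_z}E(mg)\,dm\ \ll\ \|\phi\|_\infty^2\,,\\
\text{where}\quad E(g)=\int_\A\int_{\A/\Q}|J(n_{24}(u)\nu(x)g)|^2\,dx\,du\,.
\end{gathered}
\end{equation}

Fix a nonnegative $\theta\in C_c(M(\A))$, supported in $M_1$, with $\theta(1)>0$. The function
\[
\Theta(m)=\sum_{\tau\in T_1(\Q)}\int_{N_M(\A)}\theta(n\tau m)\,dn
\]
is continuous and compactly supported on $T_1(\Q)N_M(\A)\backslash M(\A)$, hence bounded. Conjugation by $a(z)$ multiplies the coordinates $13,24,25$ of $N_M$ by $z$ and fixes $45$. Therefore, uniformly in $g$,
\begin{equation}\label{localized}
\begin{aligned}
&\int_{M(\A)}E(a(z)mg)\,\theta(m)\,dm\\
&\qquad=\ |z|^3\int_{T_1(\Q)N_M(\A)\backslash M_z}E(mg)\,\Theta(a(z)^{-1}m)\,dm\ \ll\ |z|^3\|\phi\|_\infty^2\,.
\end{aligned}
\end{equation}

Next we pass from $J$ to $K$ by an exchange of roots, a device systematized in \cite{GRS}. The commutator of $n_{32}(y)$ and $n_{24}(u)$ is $n_{34}(uy)$. So the Fourier coefficients of $u\mapsto\phi^D(n_{24}(u)g)$ are the numbers $K(n_{32}(r)g)$, $r\in\Q$, and those of $y\mapsto\phi^D(n_{32}(y)g)$ are the numbers $J(n_{24}(r)g)$. By Parseval's identity,
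\begin{equation}\label{exchange}
\int_\A|K(n_{32}(y)g)|^2\,dy\ =\ \int_\A|J(n_{24}(u)g)|^2\,du\,,
\end{equation}
since both sides equal the integral of $|\phi^D(n_{24}(u)n_{32}(y)g)|^2$ over $(\A/\Q)^2$. Moreover
\[
n_{32}(y)\,\nu(x)\,n_{32}(-y)=n_{13}(x)\,n_{12}(-xy)\,n_{24}(x)\,n_{34}(xy),
\]
so $|K(n_{32}(y)\nu(x)g)|=|K(n_{13}(x)n_{32}(y)g)|$. Put
\[
\mathcal K_\phi(g)=\int_{\A/\Q}|K(n_{13}(x)g)|^2\,dx\,.
\]
Then (\ref{exchange}) and the relation $n_{32}(y)a(z)=a(z)n_{32}(yz)$ give
\[
E(a(z)g)=\int_\A\mathcal K_\phi(n_{32}(y)a(z)g)\,dy=|z|^{-1}\int_\A\mathcal K_\phi(a(z)n_{32}(y)g)\,dy\,.
\]
Insert this in (\ref{localized}), restrict $y$ and $m$ to small neighborhoods of the identity, and integrate over $g$ in a large compact set. For every compact $\Omega\subset G(\A)$ we obtain
\begin{equation}\label{averaged}
\int_\Omega\mathcal K_\phi(a(z)g)\,dg\ \ll_\Omega\ |z|^4\|\phi\|_\infty^2\,.
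\end{equation}

By the Dixmier--Malliavin theorem \cite{DM}, $\phi$ is a finite sum $\sum_i\pi(\eta_i)\phi_i$, with $\eta_i\in C_c^\infty(G(\A))$ and smooth vectors $\phi_i$. The Cauchy--Schwarz inequality bounds $\mathcal K_\phi(a(z))$ by a constant times the sum of the integrals (\ref{averaged}) for the $\phi_i$. This proves the proposition.
\end{proof}

\section{Sums of Kloosterman sums}\label{sec:kloosterman}

We embed $H=GL(2)$ in the upper left corner of $G$, put $n(x)=n_{12}(x)$, and let $N\subset H$ be the group of these elements. Let $W=\prod_vW_v$ be the $\psi$-Whittaker function of a factorizable $\phi$, and define
\begin{equation}\label{fdef}
f(h)=|\det h|^{-1}W(h),\qquad P_f(h)=\sum_{\gamma\in N(\Q)\backslash H(\Q)}f(\gamma h)\qquad(h\in H(\A)).
\end{equation}
We recall two standard facts. First, $\sum_\gamma W(\gamma g)$ is the Fourier coefficient of $\phi$ along $\langle14,15,24,25,34,35,45\rangle$ for the character $\psi(y_{34}+y_{45})$. The function $P_f$ and its derivatives decrease rapidly on $H(\Q)\backslash H(\A)$, the central direction included \cite{Cogdell}. Second, every smooth function $f_\infty$ on $H(\R)$ which satisfies $f_\infty(n(x)h)=e(x)f_\infty(h)$ and has compact support modulo $N(\R)$ arises from some $W_\infty$. This is because the Kirillov model of $\pi_\infty$ contains all smooth functions of compact support \cite{Jdist,Kem}. We call such an $f_\infty$ \emph{compactly supported}.

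In this section $W_\ell$ is the normalized spherical vector for every $\ell$. We denote the corresponding factor of $f$ by $f_\ell^\circ$. By the Shintani formula, the product of the $f_\ell^\circ$ at $\diag(nm,m)$ is $A(|n|,|m|)/|nm|$ if $n$ and $m$ are integers, and zero for other $n,m\in\Q^\times$. For real $z>0$, put
\begin{equation}\label{btdef}
b_t(z)=\int_{\A/\Q}\ \sum_{\gamma\in N(\Q)\backslash H(\Q),\ \gamma_{21}=t}f(\gamma\,n(x)a(z))\,\psi(-x)\,dx\,.
\end{equation}
This vanishes unless $t\in\Z$. The $(2,3)$ entry of $\gamma n_{13}(x)\gamma^{-1}$ is $\gamma_{21}x$, and consequently $K(n_{13}(x)a(z))=z^2\sum_tb_t(z)\psi(tx)$. Proposition~\ref{key} now reads
\begin{equation}\label{parseval}
\sum_{t\in\Z}|b_t(z)|^2\ \ll_{f_\infty}\ 1\qquad\text{for all } z>0\,.
\end{equation}
If $f_\infty$ varies among the functions with a fixed compact support, the uniform boundedness principle shows that the implied constant is at most the square of some $C^k$ norm of $f_\infty$.

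To make $b_t$ explicit, write $[D;t,d]=\ttwo0{-D/t}td$, and
\begin{equation}\label{orbital}
O(D,\tau)=|\tau|^{-1}\int_\R f_\infty([D;\tau,\delta])\,e(-\delta/\tau)\,d\delta\,.
\end{equation}

\begin{lem}\label{explicit}
We have $b_0(z)=\sum_{m\ne0}A(1,|m|)\,|m|^{-1}f_\infty(a(mz))$. For $t\ne0$,
\[
b_t(z)=\sum_{mc=|t|}\ \sum_{n\ne0}\frac{A(|n|,m)}{|n|m}\,S(n,1;c)\,O(z^2nm^2,zt)\,.
\]
\end{lem}

\begin{proof}
For $t=0$ we may take $\gamma=\diag(nm,m)$, and the integral over $x$ forces $n=1$. For $t\ne0$ the cosets are represented by the matrices $[D;t,d]=[D;t,0]\,n(d/t)$, with $D\in\Q^\times$ and $d\in\Q$. The sum over $d$ unfolds the integral to $\A$. The real factor is $O(z^2D,zt)$. The finite factor is unchanged by $t\mapsto-t$, so suppose $t>0$. It is then the sum, over integers $d$ modulo $t$, of $e(d/t)$ times the finite part of $f([D;t,d])$. Write $t=mc$ and $d=md'$ with $(c,d')=1$, and $D=nm^2$. If $k\in SL(2,\Z)$ has bottom row $(c,d')$, then
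\[
[D;t,d]=n(-nk_{11}/c)\,\diag(nm,m)\,k,\qquad k_{11}d'\equiv1\pmod c\,.
\]
The finite part of $f$ at this point vanishes unless $n\in\Z$, in which case it equals $e(nk_{11}/c)A(|n|,m)/|n|m$. Summing over $d'$ gives $S(n,1;c)$.
\end{proof}

The matrices $[D;\tau,\delta]$ parametrize an open subset of $N(\R)\backslash H(\R)$. So every function in $C_c^\infty(\R^\times\times\R^\times)$ has the form (\ref{orbital}) for some compactly supported $f_\infty$. Take $O(D,\tau)=D\tau^{-2}w(D\tau^{-2})\,w_1(\tau)$, where $w_1\in C_c^\infty(0,\infty)$ equals $1$ on $[\half,1]$, and take $z=1/C$. Then (\ref{parseval}) gives the part $C/2\le t\le C$ of theorem~\ref{meansquare}. The theorem follows by dyadic summation.

Our second estimate is for small moduli. It uses only functional equations and the large sieve.

\begin{prop}\label{small}
Let $C,U,X\gg1$. For positive integers $c,m$, let $u_{c,m}$ be an integer prime to $c$, and let $w_{c,m}$ be a smooth function supported in a fixed compact subset of $(0,\infty)$, with $w_{c,m}^{(j)}\ll_jU^j$ for $j\ge0$. Then
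\begin{multline*}
\sum_{C\le cm\le2C}\frac1{cm}\,\Big|\sum_{n\ge1}\frac{A(n,m)}{\sqrt n}\,S(n,u_{c,m};c)\,w_{c,m}\Big(\frac{nm^2}X\Big)\Big|\\
\ll\ (CUX)^\ep\big(CU^{1/2}+(CU)^{5/2}X^{-1/2}\big).
\end{multline*}
\end{prop}

\begin{proof}
Fix $w_0\in C_c^\infty(0,\infty)$ equal to $1$ on all the supports. For a primitive Dirichlet character $\chi$, put
\[
Z_\chi(Y,v)=\sum_{n\ge1}A(n,1)\chi(n)\,n^{-1/2-iv}\,w_0(n/Y)\,.
\]
This vanishes unless $Y\gg1$. We claim that for $Q,V\ge1$,
\begin{equation}\label{meanvalue}
\sum_{q\le Q}\ \sideset{}{^*}\sum_{\chi\,(q)}\int_{-V}^V|Z_\chi(Y,v)|^2\,dv\ \ll\ (QV)^\ep\big(Q^2V+(QV)^5/Y\big).
\end{equation}
The function $L(s,\pi\otimes\chi)$ is entire, and $L(\half+s,\pi\otimes\chi)=\gamma_\chi(s)L(\half-s,\widetilde\pi\otimes\bar\chi)$. In the strip $-1\le\re s\le0$, the factor $\gamma_\chi(s)$ is holomorphic and $O\big((q(1+|s|))^{-5\re s}\big)$. If $\widehat w_0$ is the Mellin transform of $w_0$, then
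\[
Z_\chi(Y,v)=\frac1{2\pi i}\int_{\re s=-1}\widehat w_0(s)\,Y^s\gamma_\chi(s+iv)\sum_{n\ge1}\overline{A(n,1)\chi(n)}\,n^{-1/2+s+iv}\,ds\,.
\]
Divide the sum into dyadic blocks $n\asymp R$, and put $R_0=(QV)^5/Y$. For the blocks with $R\le R_0$, move the contour to $\re s=0$. Gallagher's large sieve \cite{Gal} bounds the mean square of $\sum_{n\le R}a_n\chi(n)n^{iv}$ over our family by $O\big((Q^2V+R)\sum|a_n|^2\big)$. By (\ref{bounds}), a block therefore has $L^2$ norm $O\big((Q^2V+R)^{1/2}\min(1,R_0/R)\big)$. Summing over $R$ proves (\ref{meanvalue}).

Let $\rho_r(n)$ denote the Ramanujan sum modulo $r$. For $(u,c)=1$, expanding $S(n,u;c)$ in characters of $u$ and evaluating the imprimitive Gauss sums gives
\begin{equation}\label{characters}
S(n,u;c)=\frac1{\varphi(c)}\sum_{\substack{qr=c\\(q,r)=1}}\mu(r)\rho_r(n)\sideset{}{^*}\sum_{\chi\,(q)}\tau(\bar\chi)^2\,\chi(un\bar r^2)\,.
\end{equation}
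For squarefree $r$, define $\kappa_{r,m}$ by
\[
\sum_{n}A(n,m)\rho_r(n)n^{-s}=L(s,\pi)\sum_d\kappa_{r,m}(d)d^{-s}.
\]
To compute it, put $Q_\ell(x)=\prod_i(1-\alpha_{\ell,i}x)$ and $R_b(x)=Q_\ell(x)\sum_{a\ge0}A(\ell^a,\ell^b)x^a$. Then $R_0=1$, and for $b\ge1$,
\[
R_b(x)=\sum_{j=0}^3(-1)^j\,s_{(b,b,1^j)}(\alpha_\ell)\,x^j .
\]
Indeed, when Pieri's rule is applied to $\sum_j(-1)^js_{(a-j)}s_{(b,b,1^j)}$, each shape with at least three rows occurs for two consecutive values of $j$, and only $s_{(a+b,b)}$ remains. If $\ell^b$ exactly divides $m$, the Euler factor of $\kappa_{r,m}$ at $\ell$ is $R_b$ when $\ell\nmid r$, and $(\ell-1)R_b-\ell A(1,\ell^b)Q_\ell$ when $\ell\mid r$. No variable occurs in $s_{(b,b,1^j)}$ to a power above $b$. By (\ref{bounds}), the coefficients of $R_b$ are thus $O((b+1)^{10}\ell^b)$, and the $j$-th coefficient of $Q_\ell$ is $O(\min(\ell,\ell^{j/2}))$. It follows that
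\begin{equation}\label{kappa}
\sum_d|\kappa_{r,m}(d)|\,d^{-1/2}\ll(rm)^{1+\ep},\qquad\sum_d|\kappa_{r,m}(d)|\ll(r^2m)^{1+\ep}.
\end{equation}

Now write $w_{c,m}(y)=\frac1{2\pi}w_0(y)\int\widehat w_{c,m}(iv)y^{-iv}dv$. We have $\int|\widehat w_{c,m}(iv)|^2dv\ll1$, and the integral may be cut off at $V=U(CUX)^\ep$ with negligible error. Insert (\ref{characters}) and fix $r$ and $m$, so that $q\asymp Q=C/rm$. The coefficient of each $\chi$ is $O(C^{\ep-1}r^{-1})$, and the sum over $n$ becomes
\[
\sum_d\kappa_{r,m}(d)\,\chi(d)\,d^{-1/2-iv}\,Z_\chi(X/m^2d,\,v)\,.
\]
By Cauchy--Schwarz, (\ref{meanvalue}) and (\ref{kappa}), the pair $(r,m)$ contributes at most $(CUX)^{O(\ep)}$ times
\[
\frac Q{Cr}\Big(rm\,QV^{1/2}+r^2m^2\,\frac{(QV)^{5/2}}{X^{1/2}}\Big)=\frac{CV^{1/2}}{r^2m}+\frac{(CV)^{5/2}}{r^{5/2}m^{3/2}X^{1/2}}\,.
\]
Summation over $r,m\le2C$ completes the proof.
\end{proof}

\section{Large level}\label{sec:level}

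In this section we prove part a) of theorem~\ref{mainthm}. We first choose the data at the real place. For a generic unitary representation $\sigma_\infty$ of $PGL(2,\R)$, put
\begin{equation}\label{weight}
h(\sigma_\infty,s)=\sum_{W'}W'(1)\int_{N(\R)\backslash H(\R)}f_\infty(g)\,\overline{W'(g)}\,|\det g|^s\,dg\,,
\end{equation}
where $W'$ runs through an orthonormal basis of the Whittaker model for the Kirillov inner product. Take
\[
f_\infty(g)=\int_\R\overline{(\eta*\eta^*)(n(x)g)}\,e(-x)\,dx,\qquad\eta\in C_c^\infty(H(\R)).
\]
Then $h(\sigma_\infty,0)=\sum_{W'}|(\sigma_\infty(\eta)W')(1)|^2\ge0$. For any given $\sigma_\infty$ this is positive when $\eta$ is close to a delta function, and it is continuous in the parameter of $\sigma_\infty$. The real components of the forms in $\mathcal F(p)$ lie in a compact set independent of $p$, by Selberg's bound on exceptional eigenvalues. Adding finitely many such functions, we fix a compactly supported $f_\infty$ with
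\begin{equation}\label{hpositive}
h(\sigma_\infty,0)\ge0\ \ \text{for all $\sigma_\infty$},\qquad h(\sigma_\infty,0)\ge1\ \ \text{for $\sigma\in\mathcal F(p)$}.
\end{equation}

The archimedean functional equation \cite{Jarch} provides a function $\widetilde f_\infty$, coming as in (\ref{fdef}) from the Whittaker model of $\widetilde\pi_\infty$, whose weight (\ref{weight}) satisfies
\begin{equation}\label{localfe}
\widetilde h(\sigma_\infty,-s)=\gamma(\half+s,\pi_\infty\times\sigma_\infty)\,h(\sigma_\infty,s)\qquad\text{for all }\sigma_\infty\,.
\end{equation}
Here the auxiliary unipotent integration on the dual side has been absorbed into the vector, as in \cite[\S6]{Jarch}, and we have used that $g\mapsto{}^tg^{-1}$ is inner on $PGL(2)$. Since $\pi_\infty$ is tempered, the usual bounds for Whittaker functions \cite{Jarch,Wallach} give
\begin{equation}\label{gauge}
(y\partial_y)^j\widetilde f_\infty(\diag(yr,r)k)\ \ll_{j,A}\ (|y|r)^{1-\ep}(1+|y|+r)^{-A}
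\end{equation}
for $y\ne0$, $r>0$ and $k\in SO(2)$.

Let $\iota$ and $\iota_0$ be the characteristic functions of the sets of matrices in $H(\Q_p)$ with bottom row in $p\Z_p\times\Z_p^\times$ and in $p\Z_p\times p\Z_p$, respectively. Put $w_p=\ttwo0{-1}p0\in H(\Q_p)$. We define a function $f_1$ for $\pi$ and a function $f_2$ for $\widetilde\pi$. Their real components are $f_\infty$ and $\widetilde f_\infty$, they are spherical at $\ell\ne p$, and
\[
f_{1,p}=(\iota+\iota_0)f_p^\circ,\qquad f_{2,p}(g)=(\iota\widetilde f_p^\circ)(gw_p)\,.
\]
Both have the form (\ref{fdef}), because multiplication by a Schwartz function of the bottom row is achieved by averaging the vector over $\langle13,23\rangle$. Put
\[
\beta_i(z)=\int_{\A/\Q}P_{f_i}(n(x)a(z))\,\psi(-x)\,dx,\qquad I_i(s)=\int_0^\infty\beta_i(z)\,z^{2s}\,\frac{dz}z\,.
\]
The $I_i$ are entire, and decrease rapidly in vertical strips.

\begin{lem}\label{spectral}
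Let $z_1=p^{-4/3}$ and $z_2=p^{-2/3}$. There are weights $\rho(\sigma)\gg_{\sigma_\infty}p^{-\ep}$, locally uniformly in $\sigma_\infty$, such that
\[
\sum_{\sigma}\rho(\sigma)\,h(\sigma_\infty,0)\,L(\half,\pi\times\sigma)=(p+1)\sum_{i=1}^2\int_{z_i}^\infty\beta_i(z)\,\frac{dz}z+O(p^{1+\ep}),
\]
where $\sigma$ runs through the cuspidal representations of $PGL(2,\A)$ of conductor $p$.
\end{lem}

\begin{proof}
Integrating $P_{f_i}\,|\det|^s$ over the center gives a rapidly decreasing function on $PGL(2,\Q)\backslash PGL(2,\A)$, of level $K_0(p)$. Its Whittaker coefficient at the identity is $I_i(s)$. We expand it spectrally, using the invariant probability measure; see \cite[\S2.2]{MV}. Its inner products with cusp forms and Eisenstein series are Rankin--Selberg integrals for $GL(5)\times GL(2)$. The one-dimensional representations have no Whittaker coefficient. So
\begin{equation}\label{newold}
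(p+1)I_1(s)=G_1(s)+E_1(s),\qquad(p+1)p^{-s}I_2(s)=G_2(s)+E_2(s),
\end{equation}
where $G_i$ comes from the cusp forms of conductor $p$, and $E_i$ from the cuspidal and continuous spectrum of conductor $1$.

Put $x=p^{-1/2-s}$. The support of $\iota$ is the union of the sets $N(\Q_p)\diag(p^a,1)K_0(p)$. Hence the local integral of $\iota f_p^\circ$ against a $K_0(p)$-invariant Whittaker function $W'$ is
\begin{equation}\label{localintegral}
\frac1{p+1}\sum_{a\ge0}A(p^a,1)\,p^{a/2}\,\overline{W'(\diag(p^a,1))}\,x^a .
\end{equation}
For the normalized newvector of a representation of conductor $p$, this is $L_p(\half+s,\pi\times\sigma)/(p+1)$. The function $\iota_0f_p^\circ$ is $H(\Z_p)$-invariant, and contributes nothing for such $\sigma$. The element $w_p$ acts on the newvector by the local root number $\eta_\sigma=\pm1$. Thus
\begin{align*}
G_1(s)&=\sum_\sigma\rho(\sigma)\,h(\sigma_\infty,s)\,L(\half+s,\pi\times\sigma),\\
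G_2(s)&=\sum_\sigma\rho(\sigma)\,\eta_\sigma\,\widetilde h(\sigma_\infty,s)\,L(\half+s,\widetilde\pi\times\sigma).
\end{align*}
Here $\rho(\sigma)\asymp1/L(1,\Ad\sigma)$, which has the stated lower bound \cite{Iw}. The $\ep$-factor of $\pi_p\times\sigma_p$ at $\half+s$ is $\eta_\sigma^5p^{-5s}$. With (\ref{localfe}), the global functional equation becomes
\begin{equation}\label{globalfe}
G_1(-s)=p^{5s}G_2(s)\,.
\end{equation}

We claim that
\begin{equation}\label{old}
\int_{\re s=\ep}|E_i(s)|\,|ds|\ \ll\ p\,.
\end{equation}
If spherical data are used at $p$, the spectral expansion is independent of $p$, and it converges absolutely together with the integral over $s$. So it suffices to show that, for $\sigma$ of conductor $1$, the contribution to $E_i$ is $O(p)$ times the spherical one. The $K_0(p)$-invariant vectors in $\sigma_p$ are spanned by the spherical vector and its translate by $w_p$. Their normalized inner product is $p^{1/2}\lambda_\sigma(p)/(p+1)$. This is bounded away from $\pm1$, since $|\lambda_\sigma(p)|\le p^{1/4}+p^{-1/4}$. Their Whittaker functions take the values $1$ and $0$ at the identity. It remains to bound the local integrals against these two vectors.

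For $i=0$ and $i=1$ respectively, (\ref{localintegral}) is $(p+1)^{-1}p^{i/2}\sum_aA(p^a,1)\lambda_\sigma(p^{a-i})x^a$. Write $Q_p(x)=\sum_jq_jx^j$, and put $\lambda_\sigma(p^{-1})=0$, $\lambda_\sigma(p^{-2})=-1$. Expressing $\lambda_\sigma$ through its Satake parameters, we find
\[
L_p(\half+s,\pi\times\sigma)^{-1}\sum_{a\ge0}A(p^a,1)\lambda_\sigma(p^{a-i})x^a=-\sum_{j=0}^5q_j\,\lambda_\sigma(p^{i+j-2})\,x^j=:Y_i\,.
\]
Since $q_j\ll\min(p,p^{j/2})$ and $\lambda_\sigma(p^k)\ll p^{k/2}$ for $0\le k\le4$, we have $Y_i\ll p^{i/2}$ when $\re s\ge0$. The local integral of $\iota_0f_p^\circ$ against the spherical vector is $(1-Y_0)L_p(\half+s,\pi\times\sigma)$, and it vanishes on the orthogonal complement. After multiplication by $p+1$, each of these integrals is $O(p)$ times the local $L$-factor. This proves (\ref{old}).

By the residue theorem and (\ref{globalfe}),
\[
G_1(0)=\frac1{2\pi i}\int_{\re s=\ep}\big(G_1(s)\,z_1^{-2s}+G_2(s)\,p^{5s}z_1^{2s}\big)\,\frac{ds}s\,.
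\]
Now insert (\ref{newold}) and (\ref{old}), and note that $p^4z_1^2=z_2^{-2}$. Mellin inversion gives the lemma.
\end{proof}

It remains to estimate the $\beta_i$. On the support of $f_p^\circ$, the function $\iota+\iota_0$ imposes just the condition that the $(2,1)$ entry lie in $p\Z_p$. Hence $\beta_1(z)=\sum_{p\mid t}b_t(z)$. Since $f_\infty$ is compactly supported, $b_t(z)$ vanishes unless $z\ll1$ and $|t|\ll1/z$. By (\ref{parseval}) and Cauchy--Schwarz, $\beta_1(z)\ll(1+1/pz)^{1/2}$. Therefore
\begin{equation}\label{first}
(p+1)\int_{z_1}^\infty|\beta_1(z)|\,\frac{dz}z\ \ll\ p\log p+p^{1/2}z_1^{-1/2}\ \ll\ p^{7/6}.
\end{equation}

We compute $\beta_2$ as in lemma~\ref{explicit}. Right multiplication by $w_p$ takes a bottom row $(t,d)$ to $(pd,-t)$. So $t$ must be a unit at $p$, in particular nonzero, and $d$ must lie in $\Z_p$. In that case $[D;t,d]w_p\in\diag(pD,1)K_0(p)$. The integrals at the other primes are unchanged. Writing $D=nm^2/p$, we obtain
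\[
\beta_2(z)=\sum_{p\nmid t}\ \sum_{mc=|t|}\ \sum_{n\ne0}\frac{\overline{A(|n|,m)}}{|n|m}\,S(n,\bar p\,;c)\,\widetilde O(z^2nm^2/p,\,zt)\,,
\]
where $\widetilde O$ is the integral (\ref{orbital}) for $\widetilde f_\infty$. Put $\tau=zt$ and $r=(\tau^2+\delta^2)^{1/2}$. The Iwasawa decomposition is
\[
[D;\tau,\delta]=n(-y\delta/\tau)\,\diag(yr,r)\,k_{\tau,\delta}\,,\qquad y=D/r^2 .
\]
With $w_{\tau,\delta}(y)=|y|^{-1/2}e(-y\delta/\tau)\widetilde f_\infty(\diag(yr,r)k_{\tau,\delta})$, this gives
\[
|\beta_2(z)|\le p^{-1/2}\int_\R\sum_{p\nmid t}\frac1{r|t|}\sum_{mc=|t|}\Big|\sum_{n\ne0}\frac{\overline{A(|n|,m)}}{|n|^{1/2}}\,S(n,\bar p\,;c)\,w_{\tau,\delta}\Big(\frac{z^2nm^2}{pr^2}\Big)\Big|\,d\delta\,.
\]
Separate the signs of $t$ and $n$. Divide into dyadic ranges $r\asymp R$ and $|t|\asymp C$, and smoothly into ranges $|y|\asymp Y$. A range is empty unless $1\ll C\ll R/z$ and $X:=pR^2Y/z^2\gg1$. The variable $\delta$ runs over an interval of length $O(R)$, which cancels the factor $1/r$. By (\ref{gauge}), the weight is $R^{1-\ep}Y^{1/2-\ep}(1+R+Y)^{-A}$ times a function allowed in proposition~\ref{small}, with $U=1+YR/zC$. Note that $CU\ll(1+Y)R/z$. For each $\delta$, that proposition, applied to $\widetilde\pi$, gives the bound
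\[
(CUX)^\ep\,R^{1-\ep}Y^{1/2-\ep}(1+R+Y)^{3-A}\Big(\frac Rz+\frac{(R/z)^{3/2}}{(pY)^{1/2}}\Big).
\]
We sum over the nonempty ranges and rename $\ep$ and $A$. For $z\ge z_2$ the result is
\[
\beta_2(z)\ \ll\ p^\ep\,\big(p^{-1/2}z^{-1}+p^{-1}z^{-3/2}\big)(1+z)^{-A}.
\]
Consequently
\begin{equation}\label{second}
(p+1)\int_{z_2}^\infty|\beta_2(z)|\,\frac{dz}z\ \ll\ p^{\ep}\big(p^{7/6}+p\big).
\end{equation}
By (\ref{first}) and (\ref{second}), the sum in lemma~\ref{spectral} is $O(p^{7/6+\ep})$. All of its terms are nonnegative, by (\ref{positive}) and (\ref{hpositive}). Discarding those with $\sigma\notin\mathcal F(p)$ proves part a).

\section{Large eigenvalue}\label{sec:eigenvalue}

For part b) we need (\ref{parseval}) with an oscillating weight.

\begin{lem}\label{oscillating}
Let $T\ge2$ and $1\ll X\le T^{10}$, and let $w$ be a smooth function supported in a fixed compact subset of $(0,\infty)$. Write $\xi=\sqrt n/c$. For some fixed $k$, and either sign,
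\[
\sum_{t\le\sqrt X/T}\ \Big|\sum_{mc=t}\sum_{n\ge1}\frac{A(n,m)\,S(n,1;c)}{cm\sqrt n}\,\frac{e(\pm2\xi)}{\xi^{1/2}}\,w\Big(\frac{nm^2}X\Big)\Big|^2\ \ll\ \|w\|_{C^k}^2\,.
\]
\end{lem}

\begin{proof}
Let $\eta_1$ and $\eta_2$ be bump functions, equal to $1$ near $\mp1$ and on $[-1,1]$ respectively, with $\eta_1$ supported close to $\mp1$. Define a compactly supported $f_\infty$ by
\[
f_\infty\ttwo{D/\delta}0\tau\delta=w(D)\,\eta_1(\delta/\sqrt D)\,\eta_2(\tau)\,.
\]
We have $[D;\tau,\delta]=n(-D/\tau\delta)\ttwo{D/\delta}0\tau\delta$. For $0<\tau\le1$ and $\xi=\sqrt D/\tau$, stationary phase gives
\begin{align*}
O(D,\tau)&=w(D)\,\xi\int\eta_1(u)\,e\big(-\xi(u+u^{-1})\big)\,du\\
&=w(D)\,\xi^{1/2}e(\pm2\xi)\Big(\sum_{j<J}c_j\xi^{-j}+O(\xi^{-J})\Big),
\end{align*}
with $c_0\ne0$. Apply (\ref{parseval}) and lemma~\ref{explicit} with $z=X^{-1/2}$. Then $\tau=zt\le1/T$ and $\xi=\sqrt n/c$. The bound persists if $w(D)$ is replaced by $w(D)D^{-j/2}$ and the $t$-th term is multiplied by $\tau^j\le1$. That operation multiplies $O(D,\tau)$ by $\xi^{-j}$. A fixed linear combination of these functions equals $w(D)\xi^{1/2}e(\pm2\xi)(1+O(\xi^{-J}))$. For a large fixed $J$, the remainder is acceptable by trivial estimation, since $\xi\gg T$. Finally $\xi^{1/2}/nm=\xi^{-1/2}/(cm\sqrt n)$.
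\end{proof}

Let $d\sigma$ be the Kuznetsov measure of level one. Up to positive constants, it gives $u_j$ the mass $1/L(1,\Ad u_j)$, and the Eisenstein series of parameter $t$ the density $|\zeta(1+2it)|^{-2}$. Let $\epsilon_\sigma=\pm1$ denote the parity of $\sigma$, equal to $1$ for Eisenstein series. For an even, entire function $h$ of rapid decay in horizontal strips, put
\[
g(u)=\int_\R h(t)\,t\tanh(\pi t)\cos(2tu)\,dt,
\]
\[
H^+(x)=\int_\R g(u)\cos(x\cosh u)\,du,\qquad H^-(x)=\int_\R g(u)\cos(x\sinh u)\,du\,.
\]
With absolute constants $c_0$ and $c_\pm$, the Kuznetsov formulas \cite{IK,Young} are
\begin{equation}\label{kuznetsov}
\begin{aligned}
\int\lambda_\sigma(n)h(t_\sigma)\,d\sigma&=c_0\,\delta_{n=1}\,g(0)+c_+\sum_{c\ge1}\frac{S(n,1;c)}c\,H^+\Big(\frac{4\pi\sqrt n}c\Big),\\
\int\epsilon_\sigma\lambda_\sigma(n)h(t_\sigma)\,d\sigma&=c_-\sum_{c\ge1}\frac{S(n,-1;c)}c\,H^-\Big(\frac{4\pi\sqrt n}c\Big).
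\end{aligned}
\end{equation}

Let $T$ be large and $\Delta=T^{1-\ep}$. We use the functions
\begin{equation}\label{testfunction}
h(t)=h_0\Big(\frac{t-T}\Delta\Big)+h_0\Big(\frac{-t-T}\Delta\Big),\qquad h_0(x)=P(x)e^{-x^2},
\end{equation}
where $P$ is a polynomial of bounded degree with bounded coefficients. Call a quantity negligible if it is $O(T^{-A})$ for a fixed $A$ which may be taken as large as we please. The transforms of (\ref{testfunction}) have the following well known properties, cf.\ \cite[\S7]{Young}. Up to negligible errors,
\begin{equation}\label{kernels}
\begin{aligned}
H^+(x)&=T^2x^{-1/2}\sum_\pm e^{\pm ix}V_\pm(x),&&\text{and $H^+(x)=0$ for $x\le T^{2-3\ep}$,}\\
H^-(x)&=T\,V(x),&&\text{and $H^-(x)=0$ unless $x\asymp T$,}
\end{aligned}
\end{equation}
where $(x\partial_x)^j$ applied to $V_\pm$ or $V$ is $O_j(T^{O(\ep(j+1))})$. Indeed, $g(u)$ is $T\Delta\sum_\pm e^{\pm2iTu}g_\pm(\Delta u)$ up to a negligible error, with $g_\pm$ in a bounded set of Schwartz functions. So we may insert a cutoff to $|u|\le T^{-1+2\ep}$. Integration by parts gives the restrictions on $x$. Differentiation under the integral gives the bounds for $V$. Those for $V_\pm$ follow by substituting $\cosh u=1+v^2$ and applying Parseval's formula to $e^{\pm ixv^2}$. We also have $H^\pm(x)\ll T^{O(1)}x^{3/4}$, by a contour shift in the expression of $H^\pm$ as a Bessel transform. Together with Weil's bound, this disposes of the moduli $c$ beyond a large power of $T$.

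Write the functional equation as $L(\half-s,\pi\times\sigma)=\gamma_\sigma(s)L(\half+s,\widetilde\pi\times\sigma)$, and put $X_1=T^{16/3}$. Then $L(\half,\pi\times\sigma)$ equals
\begin{equation}\label{afe}
\frac1{2\pi i}\int_{\re s=2}\Big(X_1^sL(\half+s,\pi\times\sigma)+X_1^{-s}\gamma_\sigma(s)L(\half+s,\widetilde\pi\times\sigma)\Big)e^{s^2}\,\frac{ds}s\,.
\end{equation}
Realize $\pi_\infty$ in a principal series induced from characters $\mathrm{sgn}^{a_j}|\cdot|^{\mu_j}$, with $\sum\mu_j=0$. With $t=t_\sigma$ and $z_j=\half-s+\mu_j$, the factor $\gamma_\sigma(s)$ is a constant times
\[
\prod_{j=1}^5(2\pi)^{2z_j}\,\Gamma(1-z_j+it)\,\Gamma(1-z_j-it)\,\big((-1)^{a_j}\epsilon_\sigma\cosh\pi t-\cos\pi z_j\big).
\]
It is holomorphic for $\re s>0$. Suppose that $\re s=\ep$, $|s|\le T^{\ep/2}$ and $|t-T|\le T^{\ep/4}\Delta$. Then Stirling's formula and Taylor expansion at $t=T$ give
\begin{equation}\label{stirling}
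\gamma_\sigma(s)=\epsilon_\sigma\,T^{10s}\,P_s\Big(\frac{t-T}\Delta\Big)+\text{negligible},
\end{equation}
where $P_s$ is a polynomial of bounded degree with bounded coefficients.

We integrate (\ref{afe}) against $h(t_\sigma)\,d\sigma$, with $P=1$ in (\ref{testfunction}), and expand the series (\ref{dirichlet}). Moving the contour to the right truncates the first series at $nm^2\le T^{16/3+\ep}$ and the second at $nm^2\le T^{14/3+\ep}$. We then move it to $\re s=\ep$. The Gaussian factors restrict $s$ and $t_\sigma$ to the range of (\ref{stirling}). Finally we divide both series smoothly into dyadic pieces $nm^2\asymp X$, and apply (\ref{kuznetsov}).

Consider a piece of the first series, with weight $w(nm^2/X)$. Its diagonal term is a constant times $g(0)\sum_mA(1,m)m^{-1}w(m^2/X)$. The sum has the form $b_0(X^{-1/2})$, so this term is $O(T^{2+O(\ep)})$ by (\ref{parseval}). In the remaining terms, (\ref{kernels}) restricts $t=cm$ to $t\ll\sqrt X\,T^{-2+3\ep}$. As functions of $nm^2/X$, the factors $V_\pm(4\pi\sqrt n/c)$ depend on $c$ and $m$ only through $t$. Mellin inversion separates that dependence at a cost of $T^{O(\ep)}$. Lemma~\ref{oscillating} and Cauchy--Schwarz now bound these terms by
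\[
T^{2+O(\ep)}\big(\sqrt X/T^2\big)^{1/2}\ \ll\ T^{7/3+O(\ep)}.
\]

For a piece of the second series, (\ref{stirling}) leads to the second formula in (\ref{kuznetsov}), with $P=P_s$. By (\ref{kernels}) only the terms with $cm\asymp C=\sqrt X/T$ matter. Proposition~\ref{small}, with $U=T^{O(\ep)}$, bounds them by
\[
T^{1+O(\ep)}\big(C+C^{5/2}X^{-1/2}\big)=T^{O(\ep)}\big(X^{1/2}+X^{3/4}T^{-3/2}\big)\ \ll\ T^{7/3+O(\ep)}.
\]
We have shown that
\begin{equation}\label{moment}
\int L(\half,\pi\times\sigma)\,h(t_\sigma)\,d\sigma\ \ll\ T^{7/3+O(\ep)}.
\end{equation}

At level one all $t_\sigma$ are real, so $h(t_\sigma)\ge0$. The cuspidal terms in (\ref{moment}) are nonnegative by (\ref{positive}). The Eisenstein series of parameter $t$ contributes $|L(\half+it,\pi)|^2$, because $\pi$ is self-dual. For $t_\sigma\asymp T$ the weights in $d\sigma$ are $\gg T^{-\ep}$. Covering each dyadic interval by $O(T^\ep)$ intervals of length $\Delta$, we obtain the moment bound in part b), and with it the bound for $L(\half,\pi\times u_j)$. The bound for $L(\half+it,\pi)$ follows from the standard inequality
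\[
|L(\half+iT,\pi)|^2\ \ll\ T^\ep\Big(1+\int_{|v|\le T^\ep}|L(\half+iT+iv,\pi)|^2\,dv\Big),
\]
which is a consequence of the functional equation, as in \cite{HB}. This completes the proof of theorem~\ref{mainthm}.

\end{document}
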